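\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{intrormk}{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Calabi--Yau type is a constructible property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a family of normal projective complex varieties, the fibers of Calabi--Yau type are parametrized by a constructible set. The same holds for pairs and for singularities of log canonical type. In each fixed dimension, these properties are decidable. Constructibility fails for klt boundaries and in mixed characteristic.
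\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A normal projective variety $X$ is of \emph{Calabi--Yau type} if it carries a boundary $\Delta$ such that $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\qq 0$. These varieties are the natural setting for Shokurov's theory of complements \cite{Sho00,Sho20}. Their local counterparts, the singularities of \emph{log canonical type}, were studied by de Fernex and Hacon \cite{dFH09}. Both definitions allow $\Delta$ to have any denominator. In a family, they therefore describe a priori only a countable union of constructible sets. One has to ask whether a Zariski dense set of fibers can be of Calabi--Yau type, with growing denominators, while the generic fiber is not.

The parallel question for varieties of Fano type was studied by Choi, Li and Zhou \cite{CLZ25}, with positive answers under additional hypotheses; see also \cite{Jia25}. Ji and Moraga considered toric and cluster type pairs \cite{JM24}. For Calabi--Yau type, the known boundedness theorems for complements give an answer in two situations: when the fibers in the dense set are of Fano type \cite{Bir19}, and when they have dimension at most three \cite{Sho00,FMX19,CHX24}. We answer the question in every dimension, with no positivity or $\qq$-Gorenstein hypothesis. The terminology is explained in \S\ref{ss:pairs}.

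\begin{introthm}\label{thm:main}
Let $\mathcal X\to\mathcal Z\to T$ be morphisms of complex varieties, and let $\mathcal B=\sum b_i\mathcal B_i$ be a finite formal sum. Assume that
\begin{itemize}
\item $\mathcal X\to\mathcal Z$ is projective;
\item $\mathcal X\to T$ is flat, and its fibers $X_t$ are normal varieties; and
\item $b_i\in\qq_{\geq0}$, and each $\mathcal B_i\subset\mathcal X$ is a closed subscheme containing no fiber.
\end{itemize}
Let $B_t$ be the divisorial part of $\mathcal B|_{X_t}$. Then
\[
\{t\in T(\cc)\mid (X_t,B_t)\text{ is of Calabi--Yau type over }Z_t\}
\]
is a constructible set.
\end{introthm}

The case $\mathcal Z=T$ concerns projective varieties, and the case $\mathcal Z=\mathcal X$ concerns singularities of log canonical type.

\begin{intrormk}
Theorem \ref{thm:main} comes from a criterion that can be read off one resolution of one linear system (Proposition \ref{prop:criterion}). The criterion requires the boundedness of log canonical complements in arbitrary dimension, as predicted by Shokurov. We prove this as Theorem \ref{thm:complements}, following the lifting strategy of Birkar \cite{Bir19} and of Filipazzi, Moraga and Xu \cite{FMX19}. Two inputs are taken from preprints of 2026: the existence of good minimal models, and the bounds on indices and pluricanonical characters of log Calabi--Yau pairs \cite{OAI26,HLS26}. They are stated in \S\ref{ss:inputs}.
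\end{intrormk}

The examples of \S\ref{sec:examples} show that the set in Theorem \ref{thm:main} need not be open or closed. They also show that the theorem fails if the boundary is required to be klt, and that it fails over $\Spec\zz$. We do not settle the corresponding question for Fano type.

Our first corollary answers the question about generic fibers.

\begin{introcor}\label{cor:generic}
In the setting of Theorem \ref{thm:main}, the following are equivalent:
\begin{itemize}
\item $(X_t,B_t)$ is of Calabi--Yau type over $Z_t$ for a Zariski dense set of closed points $t$;
\item this holds for all closed points of a non-empty open subset of $T$; and
\item it holds for the geometric generic point of $T$.
\end{itemize}
\end{introcor}

The \emph{coregularity} of a projective pair $(X,B)$ is the least dimension of a stratum of a dlt model of $(X,\Delta)$, where $\Delta$ runs over the complements of $(X,B)$. It is $\infty$ if there is no complement.

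\begin{introcor}\label{cor:coreg}
If $\mathcal Z=T$, then the coregularity of $(X_t,B_t)$ is a constructible function of $t$.
\end{introcor}

\begin{introcor}\label{cor:decide}
Fix positive integers $d$ and $q$. There is an algorithm that decides whether $(X,B)$ is of Calabi--Yau type over $Z$, given a projective morphism $X\to Z$ and a divisor $B\geq 0$ over $\overline\qq$, with $X$ normal of dimension $d$ and $qB$ integral. In particular, log canonical type is decidable for normal varieties of dimension $d$.
\end{introcor}

The algorithm uses an integer depending on $d$ and $q$. We prove that this integer exists, but we do not compute it.

\section{Sketch of the proof}

The argument has three parts.

\subsection{A complement on a minimal center}
Suppose that $(X,B)$ has a complement. After running a minimal model program, $(X,B)$ is dlt and $-(K_X+B)$ is the pull-back of an ample divisor $A$ under a contraction $f\colon X\to W$. Let $V\subset W$ be minimal among the images of the strata of $(X,B)$. We bound the index of $K_X+B$ over the generic point of $V$. Then we equip $V$ with a generalized pair whose denominators are bounded. Both bounds come from a single estimate on the action of an inertia group on a residue. Since $V$ is of Fano type, it has a bounded complement.

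\subsection{Lifting}
The complement on $V$ is given by a rational function on $V$. Its pull-backs to the strata over $V$ automatically agree on their intersections. A vanishing theorem extends them to $X$, and the minimality of $V$ forces the resulting pair to be log canonical.

\subsection{Families}
Hence, Calabi--Yau type is detected by $|-n(K_X+B)|$ for a fixed $n$. More precisely, it depends only on the coefficients of the fixed part of this system on a resolution. These coefficients are constant over an open subset of the base of a family.

\section{Preliminaries}

We work over $\cc$. The algebraic closure of the function field of a complex variety is abstractly isomorphic to $\cc$, so all results also apply to geometric generic fibers. We follow the terminology of \cite{Kol13}, and that of \cite{Bir19} for b-divisors and generalized pairs.

\subsection{Pairs and complements}\label{ss:pairs}
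Let $X\to Z$ be a projective morphism with $X$ normal, and let $B\geq0$ be a $\qq$-divisor. We do not assume that $K_X+B$ is $\qq$-Cartier. A \emph{complement} of $(X,B)$ over a closed point $z\in Z$ is a $\qq$-divisor $\Delta\geq B$ such that, over a neighborhood of $z$, the pair $(X,\Delta)$ is log canonical and $K_X+\Delta\sim_\qq0$. It is an \emph{$n$-complement} if $n(K_X+\Delta)\sim0$ there. We say that $(X,B)$ is of \emph{Calabi--Yau type over $Z$} if it has a complement over every closed point. For $Z=X$, this is \emph{log canonical type}.

For a finite set $\mathcal R\subset[0,1]\cap\qq$, put $\Phi(\mathcal R)=\{1-r/l\mid r\in\mathcal R,\ l\in\zz_{>0}\}$. For a divisor $D$, we write $D^{=1}$, $D^{<1}$, and so on, for the parts of $D$ whose coefficients satisfy the given condition.

\subsection{Minimal models and uniform bounds}\label{ss:inputs}
The next theorem is due to OpenAI and to Hu, Ji and Liu; see \cite[\S1]{HLS26} and the references there.

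\begin{theorem}\label{thm:gmm}
A projective log canonical pair with pseudo-effective log canonical divisor has a good minimal model.
\end{theorem}

The relative version follows by compactifying and adding the pull-back of a general sufficiently ample divisor. We use it in the following standard form, cf. \cite{HX13}: for a $\qq$-factorial dlt pair that is pseudo-effective over a quasi-projective base, a minimal model program with ample scaling ends with a good minimal model.

\begin{theorem}[{\cite{OAI26}, \cite[Corollary 1.5]{HLS26}}]\label{thm:index}
Let $(F,\Delta)$ be a projective log canonical pair of dimension at most $d$.
\begin{enumerate}
\item If $K_F+\Delta\sim_\qq0$ and $q\Delta$ is integral, then $m_0(K_F+\Delta)\sim0$ for a positive integer $m_0=m_0(d,q)$.
\item If $m(K_F+\Delta)\sim0$, then every crepant birational self-map acts on $H^0(F,m(K_F+\Delta))$ by a root of unity whose order divides a positive integer $\ell(d,m)$.
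\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.10]{Bir19}}]\label{thm:birkar}
Let $(V,B_V,\mathbf M)$ be a projective generalized log canonical pair of dimension at most $d$. Assume that $V$ is of Fano type, the coefficients of $B_V$ lie in $\Phi(\mathcal R)$, $p\mathbf M$ is b-Cartier, and $-(K_V+B_V+\mathbf M_V)$ is nef. Then there is $G\geq0$ such that $(V,B_V+G,\mathbf M)$ is generalized log canonical and $n(K_V+B_V+G+\mathbf M_V)\sim0$, where $n$ depends only on $d$, $p$ and $\mathcal R$.
\end{theorem}

\subsection{Sources}
A \emph{crepant log structure} is a contraction $f\colon(X,\Delta)\to W$ with $(X,\Delta)$ dlt and $K_X+\Delta\sim_{\qq,W}0$. Its \emph{strata} are $X$ and the log canonical centers of $(X,\Delta)$. Its \emph{centers} are the images of the strata in $W$. A \emph{source} of a center $V$ is a stratum that is minimal among those with image $V$.

Let $m$ be even. A rational $m$-canonical form $\eta$ on $X$ is a \emph{generator at $V$} if $\dv\eta+m\Delta=0$ over a neighborhood of the generic point of $V$. We denote its Poincar\'e residue on a source $S$ by $\eta_S$.

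\begin{theorem}[{Koll\'ar \cite[\S\S4.4--4.5]{Kol13}, \cite{Kol16}}]\label{thm:kollar}
Let $f\colon(X,\Delta)\to W$ be a crepant log structure.
\begin{enumerate}
\item An intersection of centers is a union of centers, and minimal centers are normal.
\item If $S$ is a stratum, then every center contained in $f(S)$ is the image of a stratum contained in $S$.
\item Let $(X',\Delta')\to W$ be a crepant log structure that is crepant birational to $(X,\Delta)$ over $W$, possibly $(X,\Delta)$ itself. Let $S\subset X$ and $S'\subset X'$ be sources of a center $V$, and let $\eta$ be a generator at $V$. Then some birational map $S\dashrightarrow S'$ over $V$ identifies $\eta_S$ with $\eta_{S'}$.
\end{enumerate}
\end{theorem}

The fibers of $S\to V$ may be disconnected. Put $K=\cc(V)$, let $\widetilde K$ be the algebraic closure of $K$ in $\cc(S)$, and let $K'$ be a finite Galois extension of $K$ containing $\widetilde K$. For a $K$-embedding $\sigma\colon\widetilde K\to K'$, let $S_\sigma$ be a variety with function field $\cc(S)\otimes_\sigma K'$. Let $\eta_\sigma$ be the pull-back of $\eta_S$ to $S_\sigma$.

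\begin{lemma}\label{lem:conj}
For any two embeddings $\sigma$ and $\tau$, some birational map $S_\sigma\dashrightarrow S_\tau$ over $K'$ identifies $\eta_\sigma$ with $\eta_\tau$.
\end{lemma}

\begin{proof}
Choose an \'etale morphism $W'\to W$ and a point $w'\in W'$ over the generic point of $V$ with residue field $K'$. The base change of $f$ is a crepant log structure. Up to birational equivalence, the $S_\sigma$ are the components of $S\times_WW'$ over the closure of $w'$, and they are sources of this center. Apply Theorem \ref{thm:kollar}(3).
\end{proof}

\subsection{Vanishing}
We use the following theorem of Ambro and Fujino.

\begin{theorem}[{\cite[Theorem 6.3]{Fuj11}}]\label{thm:van}
Let $(Y,\Gamma)$ be log smooth with $\Gamma$ a boundary. Let $g\colon Y\to W$ and $W\to Z$ be projective, with $Z$ affine. Let $L$ be a Cartier divisor with $L\sim_\qq K_Y+\Gamma+g^*H$, where $H$ is ample on $W$. Then, for every $i$, the support of a non-zero local section of $R^ig_*\oo_Y(L)$ contains the generic point of the image of a stratum of $(Y,\Gamma)$. Moreover, $H^j(W,R^ig_*\oo_Y(L))=0$ for $j>0$.
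\end{theorem}

\section{Examples}\label{sec:examples}

Three classical constructions mark the limits of Theorem \ref{thm:main}. Throughout, $C$ is an elliptic curve with origin $o$, and $F_2$ is the non-split extension of $\oo_C$ by $\oo_C$.

\begin{example}[Neither open nor closed]\label{ex:atiyah}
Consider the blow-ups of $\pp^2$ at $16$ distinct points. If the points lie on a smooth cubic, its strict transform is a complement. If they are the base points of a general pencil of quartics, then $-K_X$ has degree $-4$ on the members of the pencil, so no multiple of $-K_X$ has sections. By semicontinuity, a very general fiber has no complement. Thus, the Calabi--Yau type locus is not open.

The non-split extensions of $\oo_C(o)$ by $\oo_C(-o)$ form a family over $\pp^1$. The general member is a sum of two line bundles, and two disjoint sections form a complement on its projectivization. Four members are twists of $F_2$. On $X=\pp(F_2)$ we have $-K_X\sim2S$ for the distinguished section $S$, and $h^0(X,kS)=1$ for all $k\geq0$. So $X$ has no complement, as observed in \cite{Sho00}. Thus, the locus is not closed.
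\end{example}

\begin{example}[Klt boundaries]
Embed $C$ as a plane cubic, and blow up eight fixed points and one moving point on it. Let $\widetilde C\sim-K_X$ be the strict transform. If $\oo_{\widetilde C}(\widetilde C)$ has finite order $k$, then $|k\widetilde C|$ is a free pencil. Two general members with coefficient $1/(2k)$ form a klt complement. Otherwise, $\widetilde C$ is the only complement. Hence, the fibers with a klt complement form a countably infinite set, which is not constructible.
\end{example}

\begin{example}[Mixed characteristic]
Take $C$ over $\qq$, and reduce $X=\pp(F_2)$ to $\overline{\mathbb F}_p$ for a large prime $p$. Multiplication by $p$ kills $H^1(C,\oo_C)$, so $F_2$ becomes trivial after this pull-back. This yields an irreducible curve $C'\equiv kS$ disjoint from $S$. It has arithmetic genus one and dominates $C$, so it is smooth. Numerically trivial divisors are torsion over $\overline{\mathbb F}_p$, so $S+\frac1kC'$ is a complement. Thus, almost all reductions of $X$ are of Calabi--Yau type, although $X$ is not.
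\end{example}

\section{The index along a center}

The goal of this section is the following statement. The idea of bounding a local index by pluricanonical representations of strata is due to Fujino \cite{Fuj01}.

\begin{proposition}\label{prop:local}
Let $f\colon(X,B)\to W$ be a crepant log structure with $\dim X\leq d$ and $qB$ integral. Then every center has a generator of degree $m$, where $m$ is a multiple of $2q$ depending only on $d$ and $q$.
\end{proposition}

We begin with the estimate on inertia, which is used again in \S\ref{sec:center}.

\begin{lemma}\label{lem:char}
Let $f\colon(X,\Delta)\to W$ be a crepant log structure with $\dim X\leq d$, and let $\eta$ be a generator of degree $m$ at a center $V$. Let $\gamma$ be an automorphism of $W$ fixing $V$ pointwise, and let $g$ be a birational self-map of $X$ covering $\gamma$. Assume that $g^*\eta=u\eta$, where $u\in\cc(W)$ is a unit at the generic point of $V$. Then $(u|_V)^{\ell(d,m)}=1$.
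\end{lemma}

\begin{proof}
Over a neighborhood of the generic point of $V$, the map $g$ is a crepant birational map between the structures $f$ and $\gamma^{-1}\circ f$. Let $S$ be a source of $V$. It is a source for both structures, with the same map to $V$. By Theorem \ref{thm:kollar}(3), there is a birational self-map $h$ of $S$ over $V$ with $h^*\eta_S=u|_V\,\eta_S$.

After base change to $K'$, the map $h$ sends $S_\sigma$ to some $S_\tau$. Composing with the map of Lemma \ref{lem:conj}, we get a birational self-map of $S_\sigma$ over $K'$ that multiplies $\eta_\sigma$ by $u|_V$. Over $\overline{K'}$, this is a crepant self-map of a component $(F,\Delta_F)$ of the geometric generic fiber of $S\to V$, and $m(K_F+\Delta_F)\sim0$. We conclude by Theorem \ref{thm:index}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $w$ be the generic point of a center $V$. We may shrink $W$ around $w$. Apply Theorem \ref{thm:index}(1) to the generic fiber of $f$, with $m_0$ divisible by $2q$. We obtain an $m_0$-canonical form $\eta_0$ with
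\[
\dv\eta_0+m_0B=f^*D
\]
for a $\qq$-Cartier $\qq$-divisor $D$ on $W$. Let $r$ be the least positive integer such that $rD=\dv h$ near $w$ for some $h\in\cc(W)$.

Let $W'$ and $X'$ be the normalizations of $W$ and $X$ in the fields obtained by adjoining $h^{1/r}$. By the minimality of $r$, these are cyclic covers of degree $r$, and
\[
\oo_{W'}=\bigoplus_{j=0}^{r-1}\oo_W(\lfloor jD\rfloor)\,h^{j/r}.
\]
A homogeneous element with $j\neq0$ has its $r$-th power in the maximal ideal at $w$, since otherwise $jD$ would be principal near $w$. Hence, there is a single point $w'$ over $w$, and the Galois group acts trivially on its residue field.

Since $f^*D$ is integral, $X'\to X$ is \'etale in codimension one. So the pull-back $(X',B')$ is log canonical, and it has a stratum over the closure of $w'$. On a dlt model, $\eta_0/h^{1/r}$ is a generator of degree $m_0$ at this center. A generator of the Galois group multiplies it by a primitive $r$-th root of unity. By Lemma \ref{lem:char}, $r$ divides $\ell=\ell(d,m_0)$. Then $\eta_0^{\ell}/h^{\ell/r}$ is a generator at $V$ of degree $m=m_0\ell$.
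\end{proof}

\section{Complements on minimal centers}\label{sec:center}

Let $f\colon(X,B)\to W$ be a crepant log structure with $\dim X\leq d$ and $qB$ integral. Let $V$ be a minimal center, and let $\eta$ be the generator given by Proposition \ref{prop:local}. Write
\begin{equation}\label{eq:A}
\dv\eta+mB=-mf^*A.
\end{equation}
Then $A$ is a $\qq$-Cartier divisor on $W$ whose support does not contain $V$. Let $(S,B_S)$ be a source of $V$, with the boundary given by adjunction. It is klt, because both $V$ and $S$ are minimal.

\begin{proposition}\label{prop:center}
Assume that $V$ is projective and $A|_V$ is ample. There are a multiple $n$ of $m$, depending only on $d$ and $q$, and a function $a\in\cc(V)^*$ such that
\[
G=A|_V+\tfrac1n\dv a\geq0
\]
and $(S,B_S+(f|_S)^*G)$ is log canonical.
\end{proposition}

When $S\to V$ has connected fibers, the bound on the moduli part in the proof below is that of \cite[Theorem 1.6]{HLS26}. We adapt the method of weights and inertia characters used there to disconnected fibers.

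\begin{proof}
If $V$ is a point, take $a=1$. So assume that $\dim V>0$.

\textbf{Step 1:} We attach a weight to each divisor over $V$.

For a prime divisor $E$ over $S$, put $\alpha(E)=1+\ord_E(\eta_S)/m$. Under a finite extension of function fields, $\alpha$ is multiplied by the ramification index. Let $P$ be a prime divisor over $V$, with uniformizer $t$. We say that $E$ lies over $P$ if $\ord_E$ restricts to a positive multiple of $\ord_P$. Define
\[
\wt(P)=\inf_{E\text{ over }P}\frac{\alpha(E)}{\ord_E(t)}.
\]
By \eqref{eq:A}, the log discrepancy of such a divisor $E$ is
\begin{equation}\label{eq:disc}
a_E(S,B_S)=\alpha(E)+\ord_E(t)\ord_P(A|_V).
\end{equation}
Thus, $c_P=\wt(P)+\ord_P(A|_V)$ is the log canonical threshold of the pull-back of $P$ over its generic point. In particular, $c_P$ is positive and rational, and the infimum is attained.

\textbf{Step 2:} We show that the infimum is attained over each extension of $P$ to $\widetilde K$.

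Use the notation of Lemma \ref{lem:conj}, and fix an extension $P'$ of $P$ to $K'$. Every extension of $P$ to $\widetilde K$ has the form $\sigma^{-1}(P')$. Since $\widetilde K$ is algebraically closed in $\cc(S)$, every divisor $E$ over $\sigma^{-1}(P')$ extends to a divisor over $S_\sigma$ lying over $P'$. So the infimum over $\sigma^{-1}(P')$ equals the infimum for $(S_\sigma,\eta_\sigma)$ over $P'$. By Lemma \ref{lem:conj}, this does not depend on $\sigma$.

\textbf{Step 3:} We show that $p\wt(P)\in\zz$ for $p=m\,\ell(d,m)$.

Enlarge $K'$ so that $k=e\wt(P)$ is an integer, where $e$ is the ramification index of $P'$ over $P$. Let $t'$ be a uniformizer of $P'$, and let $\gamma$ generate the inertia group. The residue class of $\gamma(t')/t'$ is a primitive $e$-th root of unity $\zeta$. The automorphism $\gamma$ identifies $(S_\sigma,\eta_\sigma)$ with $(S_{\gamma\sigma},\eta_{\gamma\sigma})$. By Lemma \ref{lem:conj}, it therefore lifts to a birational self-map $g$ of $S_\sigma$ that fixes $\eta_\sigma$. Put $\theta=(t')^{-mk}\eta_\sigma$. Then $g$ multiplies $\theta$ by a unit at $P'$ with residue class $\zeta^{-mk}$.

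We now construct a crepant log structure for which $\theta$ is a generator at $P'$. Let $U$ be a smooth model of $K'$ on which $\gamma$ acts and $P'$ is a divisor. We shrink $U$ equivariantly around the generic point of $P'$ when needed. Take a sufficiently high log smooth model $Y$ of $S_\sigma$, projective over $U$, and write
\[
-\tfrac1m\dv\theta=\Gamma-N,
\]
with $\Gamma$ and $N$ effective and without common components. We may assume that all their vertical components dominate $P'$. By Step 2, $\Gamma$ is a boundary, and it has a component $E$ of coefficient one over $P'$. Since $B_S\geq0$, the horizontal part of $N$ is exceptional over the base change of $S$. So $K_Y+\Gamma\sim_\qq N$ has Iitaka dimension zero on the generic fiber.

Run a $(K_Y+\Gamma)$-MMP over $U$. It contracts only components of $N$, so $E$ survives. On the resulting good minimal model, the transform of $N$ is the pull-back of a multiple of $P'$. It does not contain $E$, so it is zero. This is the required structure. Lemma \ref{lem:char} gives $\zeta^{mk\ell(d,m)}=1$, which means that $p\wt(P)\in\zz$.

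\textbf{Step 4:} We construct a generalized pair on $V$.

Fix a rational top form on $V$, with canonical b-divisor $\mathbf K$. Define b-divisors by
\[
\ord_P\mathbf B=1-c_P,\qquad \ord_P\mathbf M=\wt(P)-1-\ord_P\mathbf K.
\]
Then $\mathbf K+\mathbf B+\mathbf M$ is the pull-back of $-A|_V$ on every model. Let $S\to\widetilde V\to V$ be the Stein factorization. By Step 2 and the ramification formula, the pull-back of $\mathbf M$ to $\widetilde V$ is the moduli b-divisor of $(S,B_S)\to\widetilde V$. The latter is b-$\qq$-Cartier and b-nef \cite{Amb04}. Passing to a model of $V$ whose normalization in $\widetilde K$ is sufficiently high, we see that $\mathbf M$ has the same two properties. By Step 3, $p\mathbf M$ is b-Cartier.

Set $B_V=\mathbf B_V$. The generalized log discrepancy of $P$ for $(V,B_V,\mathbf M)$ is $c_P>0$, and $-(K_V+B_V+\mathbf M_V)=A|_V$ is ample. Hence, $V$ is of Fano type; see \cite[\S2.13]{Bir19}.

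\textbf{Step 5:} We control the coefficients of $B_V$.

By repeated adjunction, the coefficients of $B_S$ lie in $\Phi(\mathcal R_0)$, where $\mathcal R_0$ depends only on $d$ and $q$ \cite[Lemma 3.3]{Bir19}. Let $P$ be a prime divisor on $V$. Choose a prime divisor $E$ on $S$ dominating $P$. Let $b$ be its coefficient in $B_S$, and put $u=\ord_E(t)$. Then $b+uc_P\leq1$, so $B_V\geq0$. By \eqref{eq:disc} and Step 3,
\[
b+uc_P=1-\alpha(E)+u\wt(P)\in\tfrac1p\zz.
\]
If this number is $1$, then $c_P=(1-b)/u$ and $1-c_P\in\Phi(\mathcal R_0)$. Otherwise $b\leq1-1/p$, so $b$ and $uc_P$ range over finite sets. In both cases, $1-c_P\in\Phi(\mathcal R)$ for a finite set $\mathcal R$ depending only on $d$ and $q$.

\textbf{Step 6:} We conclude.

Theorem \ref{thm:birkar} gives a bounded $n$, which we may take divisible by $m$, and $G\geq0$ with $nG-nA|_V=\dv a$ and $\ord_PG\leq c_P$ for all $P$. If $E$ lies over $P$, then
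\[
a_E(S,B_S+(f|_S)^*G)\geq\ord_E(t)\,(c_P-\ord_PG)\geq0.
\]
Every other divisor over $S$ dominates $V$, and its log discrepancy is unchanged.
\end{proof}

\section{Lifting complements from minimal centers}

We can now bound complements. In dimension three, the statement is due to \cite{FMX19}, and Step 1 of the proof follows that paper.

\begin{theorem}\label{thm:complements}
Let $X\to Z$ be projective, with $X$ normal of dimension $d$, and let $B\geq0$ with $qB$ integral. If $(X,B)$ has a complement over $z$, then it has an $n$-complement over each point above $z$ of the Stein factorization of $X\to Z$. Here, $n$ is a multiple of $q$ depending only on $d$ and $q$.
\end{theorem}

The following extension lemma is used twice in the proof.

\begin{lemma}\label{lem:lift}
Let $(X,B)$ be log canonical, let $f\colon X\to W$ be a contraction, and let $W$ be projective over an affine variety. Assume that $-(K_X+B)\sim_\qq f^*H$ with $H$ ample. Let $V\subsetneq W$ be closed. Let $(Y,B_Y)$ be the crepant pull-back to a log resolution such that $g^{-1}(V)\cup\Supp B_Y$ is a simple normal crossing divisor, where $g\colon Y\to W$ and $g^{-1}(V)$ is a divisor. Let $D$ be the sum of the components of $B_Y^{=1}$ that map into $V$.

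Let $N\sim_\qq cg^*H$ with $c\geq0$, assume that $\Supp\{N\}\subset\Supp B_Y^{<1}$, and put $L=\lceil N-B_Y^{<1}\rceil$. Then $H^0(Y,L)\to H^0(D,L|_D)$ is surjective.
\end{lemma}

\begin{proof}
Put $\Gamma=B_Y^{=1}-D+(L-N+B_Y^{<1})$. This is a simple normal crossing boundary with $\lfloor\Gamma\rfloor=B_Y^{=1}-D$, and
\[
L-D\sim_\qq K_Y+\Gamma+(c+1)g^*H.
\]
No stratum of $(Y,\Gamma)$ maps into $V$. Indeed, such a stratum would lie in a component of $g^{-1}(V)$ other than the components that cut it out, which contradicts the normal crossing condition.

The sheaf $g_*\oo_D(L)$ is supported on $V$. By Theorem \ref{thm:van}, the connecting map $g_*\oo_D(L)\to R^1g_*\oo_Y(L-D)$ is zero, and $H^1(W,g_*\oo_Y(L-D))=0$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complements}]
We may assume that $X\to Z$ is a contraction and that $Z$ is affine. We shrink $Z$ around $z$ freely.

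\textbf{Step 1:} We reduce to a crepant log structure.

Let $\Delta$ be a complement. If $\dim Z>0$, we add to $\Delta$ a suitable combination of pull-backs of general principal divisors through $z$, so that $(X,\Delta)$ has a log canonical center in the fiber over $z$. Let $(X_1,\Delta_1)$ be a $\qq$-factorial dlt model. Let $B_1$ be the coefficientwise maximum of $\lfloor\Delta_1\rfloor$ and the strict transform of $B$.

The divisor $\Delta_1-B_1\geq0$ contains no stratum. So, for small rational $\epsilon>0$, we may run a minimal model program over $Z$ for the dlt divisor
\[
K_{X_1}+\Delta_1+\epsilon(\Delta_1-B_1)\sim_\qq-\epsilon(K_{X_1}+B_1).
\]
It ends with a dlt pair $(X_2,B_2)$ such that $-(K_{X_2}+B_2)$ is semi-ample. The program is crepant for $\Delta_1$, so it is an isomorphism at the generic point of every stratum. An $n$-complement of $(X_2,B_2)$ induces one of $(X_1,B_1)$, and then one of $(X,B)$ \cite[\S6.1]{Bir19}.

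Replace $(X,B)$ with $(X_2,B_2)$, and let $f\colon X\to W$ be the ample model of $-(K_X+B)$ over $Z$. This is a crepant log structure. It has a minimal center $V$ in the fiber over $z$. In particular, $V$ is projective. Let $A$, $S$, $n$, $a$ and $G$ be as in \S\ref{sec:center}. Notice that $A$ is ample, and that $nf^*A$ is integral by \eqref{eq:A}.

\textbf{Step 2:} We extend $a$ to a function $\tilde a\in\cc(W)$ with $\dv\tilde a+nA\geq0$.

If $V=W$, there is nothing to prove. Otherwise, apply Lemma \ref{lem:lift} with $N=ng^*A$. By \eqref{eq:A}, $N+nB_Y$ is integral, so the condition on $\{N\}$ holds. Since $V$ is minimal, every stratum of $D$ dominates $V$.

The function $g^*a$ is a rational section of $\oo_D(\lfloor N\rfloor)$. It is regular over the generic point of $V$, hence at the generic points of the double locus of $D$. On a component $D_i$ of $D$, the normal crossing condition gives $\lfloor N\rfloor|_{D_i}=\lfloor N|_{D_i}\rfloor$. So $g^*a$ is a regular section on $D_i$, because $G\geq0$. As $D$ is $S_2$ and $L\geq\lfloor N\rfloor$, we get $g^*a\in H^0(D,L|_D)$.

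Lift it to $\tilde a\in H^0(Y,L)$. The push-forward of $L$ to $X$ is $nf^*A$. Thus, $\tilde a$ is regular on the generic fiber of $f$, so it comes from $W$, and $\dv\tilde a+nA\geq0$. It is regular at the generic point of $V$, where it restricts to $a$.

\textbf{Step 3:} We check log canonicity.

Put $R_W=A+\frac1n\dv\tilde a$ and $R=f^*R_W$. Then $R\geq0$ and $n(K_X+B+R)\sim0$. Moreover, $V\not\subset\Supp R_W$ and $R_W|_V=G$.

Suppose that the log canonical threshold $c$ of $R$ over $z$ is less than one. Then some log canonical center of $(X,B+cR)$ has image $V'\subset\Supp R_W$, and $V'$ meets the fiber over $z$.

We claim that $V\cap V'\neq\emptyset$. Otherwise, apply Lemma \ref{lem:lift} to $(X,B+cR)$, with $H=(1-c)A$, $N=0$ and the closed set $V\cup V'$. Now $L$ is effective and exceptional over $X$, so $H^0(Y,L)=H^0(Z,\oo_Z)$. The function on $D$ that equals $1$ over $V$ and $0$ over $V'$ therefore comes from $Z$. This is impossible, since both $V$ and $V'$ meet the fiber over $z$.

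Take a dlt model of $(X,B+cR)$ that is an isomorphism over the generic point of $S$. It is a crepant log structure over $W$. By Theorem \ref{thm:kollar}(1), it has a center contained in $V\cap V'\subsetneq V$. By Theorem \ref{thm:kollar}(2), the strict transform of $S$ contains a smaller stratum. So $(S,B_S+cR|_S)$ is not klt. However, $(S,B_S)$ is klt, $(S,B_S+R|_S)$ is log canonical, and $c<1$. This contradiction shows that $B+R$ is an $n$-complement.
\end{proof}

\section{Proof of the theorems}

We first state the criterion. Let $X\to Z$ be projective, with $Z$ affine and $X$ normal of dimension $d$. Let $B\geq0$ with $qB$ integral, and let $n$ be as in Theorem \ref{thm:complements}. We view
\[
\mathsf H=H^0(X,-n(K_X+B))
\]
as the finite $H^0(Z,\oo_Z)$-module of rational sections $s$ of $\omega_X^{-n}$ with $\dv s\geq nB$. Such a section has a divisor on every birational model of $X$.

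If $\mathsf H\neq0$, choose non-zero generators $s_1,\dots,s_k$ and a resolution $Y\to X$ such that
\begin{equation}\label{eq:res}
\dv_Ys_i=F+M_i,
\end{equation}
where $F$ has simple normal crossing support, and the $M_i$ are effective with no common point. The divisor $F$ may have negative coefficients.

\begin{proposition}\label{prop:criterion}
The pair $(X,B)$ is of Calabi--Yau type over $Z$ if and only if $\mathsf H\neq0$ and every coefficient of $F$ is at most $n$.
\end{proposition}

\begin{proof}
For $0\neq s\in\mathsf H$, the divisor $\Delta_s=\frac1n\dv_Xs$ satisfies $\Delta_s\geq B$ and $n(K_X+\Delta_s)\sim0$. Its crepant pull-back to $Y$ is $\frac1n\dv_Ys$.

Assume that the coefficients of $F$ are at most $n$, and let $s$ be a general linear combination of the $s_i$. By Bertini's theorem, $\dv_Ys=F+M$, where $M$ is smooth and transversal to the strata of $F$. So $(X,\Delta_s)$ is log canonical.

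Conversely, assume that $(X,B)$ is of Calabi--Yau type over $Z$. Put $Z'=\Spec H^0(X,\oo_X)$. By Theorem \ref{thm:complements}, there is an $n$-complement over each closed point $z'\in Z'$. It has the form $\Delta_s$ with $s$ in the localization $\mathsf H_{z'}$. In particular, $\mathsf H\neq0$. Given a component $E$ of $F$, choose $z'$ in its image. Then $s=\sum h_is_i$ with $h_i\in\oo_{Z',z'}$, and hence $\ord_EF\leq\ord_Es\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:generic}]
We show that, after shrinking $T$, a closed fiber is of Calabi--Yau type if and only if the geometric generic fiber is. This proves the corollary. Applied to all subvarieties of $T$, it proves the theorem by Noetherian induction.

The condition is local on $\mathcal Z$, so we may assume that $\mathcal Z$ is affine. We may also assume that $T$ is smooth and affine, that $\mathcal X\to T$ is surjective, and that $\mathcal B$ is a $\qq$-divisor on the normal variety $\mathcal X$ restricting to $B_t$ on each fiber. Let $d$ be the dimension of the fibers, let $q$ be a common denominator of the $b_i$, and let $n$ be as in Theorem \ref{thm:complements}. Put
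\[
\mathcal F=\oo_{\mathcal X}(-n(K_{\mathcal X/T}+\mathcal B)).
\]
A reflexive sheaf restricts to a reflexive sheaf on the general fiber. So, after shrinking $T$, the sheaf $\mathcal F$ is flat over $T$ and $\mathcal F|_{X_t}=\oo_{X_t}(-n(K_{X_t}+B_t))$ for all $t$.

Each $H^i(\mathcal X,\mathcal F)$ is a finite module over $H^0(\mathcal Z,\oo_{\mathcal Z})$. By generic freeness, we may assume that all these modules are flat over $T$. Then a finite \v Cech complex for $\mathcal F$ has flat terms and flat cohomology. It follows that $H^0(\mathcal X,\mathcal F)$ commutes with base change.

If $H^0(\mathcal X,\mathcal F)=0$, no fiber is of Calabi--Yau type, by Proposition \ref{prop:criterion}. Otherwise, choose generators $s_i$ and a resolution $\mathcal Y\to\mathcal X$ as in \eqref{eq:res}. Shrink $T$ so that $\mathcal Y$ and all strata of $\Supp F$ are smooth and surjective over $T$, each $Y_t\to X_t$ is birational, and no $s_i$ vanishes identically on a fiber. The restrictions of these data then satisfy \eqref{eq:res} on every geometric fiber, and $F_t$ has the same set of coefficients as $F$. Thus, Proposition \ref{prop:criterion} gives the same answer on every closed fiber and on the geometric generic fiber.
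\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:coreg}]
In Step 1 of the proof of Theorem \ref{thm:complements}, start with a complement $\Delta$ that computes the coregularity. The resulting $n$-complement contains $\lfloor\Delta_1\rfloor$ on $X_1$, so it also computes the coregularity.

As above, we may shrink $T$ so that the systems $|-n(K_{X_t}+B_t)|$ are all empty or form a projective bundle $P\to T$. In the second case, stratify $P$ so that the universal pair has a simultaneous log resolution over each stratum. Log canonicity is constant on each stratum. So is the largest number of coefficient-one components through a point of the resolution, which is the largest codimension of a stratum of a dlt model. The fibers of coregularity at most $c$ are therefore parametrized by the image of a constructible subset of $P$. We conclude by Chevalley's theorem and Noetherian induction.
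\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decide}]
The integer $n$ is fixed by $d$ and $q$. Cover $Z$ by finitely many affine open sets. Over each of them, Gr\"obner basis computations produce the sheaf $\oo_X(-n(K_X+B))$ and generators of $\mathsf H$. If $\mathsf H\neq0$, algorithmic resolution of singularities \cite{BM97} produces $Y$ and $F$ as in \eqref{eq:res}. By Proposition \ref{prop:criterion}, it remains to compare the coefficients of $F$ with $n$.
\end{proof}

\end{document}
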